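\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Hol}{\operatorname{Hol}}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Instantons and the iteration of Whitehead doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Whitehead doubles of positive torus knots $T_{p,q}$ are independent in the smooth concordance group whenever the products $pq$ are distinct, and that the iterated Whitehead doubles of any one positive torus knot are independent. We also show that every graded quotient of the filtration of the concordance group by iterated doubles has infinite rank.
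\end{abstract}

\maketitle

\section{Introduction}

Two knots in $S^3$ are \emph{concordant} when they cobound a smooth annulus in $[0,1]\times S^3$, and connected sum makes the concordance classes into an abelian group $\cC$. Taking the positive untwisted Whitehead double defines a function $D\colon\cC\to\cC$. Its image consists of topologically slice knots, so only smooth invariants can say anything about it. An old conjecture \cite[Problem 1.38]{Kirby} predicts that $D^{-1}(0)=0$. Hedden and Kirk \cite{HK} proposed, more generally, that $D$ should carry independent sets (sets which freely generate a free abelian subgroup) to independent sets. They singled out the positive torus knots $T_{p,q}$, $p,q\ge2$, as a test case, and proved that the knots $D(T_{p_i,q_i})$ are independent if the products $m_i=p_iq_i$ satisfy
\begin{equation}\label{eq:HK}
m_i(2m_i-1)>m_{i-1}(4m_{i-1}-1).
\end{equation}
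This condition forces exponential growth. It holds for the knots $T_{2,2^n-1}$.

Nozaki, Sato and Taniguchi \cite{NST} later established independence of the knots $D(T_{p,q+jp})$, $j\geq0$, for each fixed pair $(p,q)$. Dai, Hedden, Mallick and Stoffregen \cite{DHMS} showed that the knots $D(T_{2,2g+1})$ span a summand of $\cC$, and treated many other companions. Related patterns are studied in \cite{PC1,HPC,So}. Our first theorem replaces \eqref{eq:HK} by the condition $m_i>m_{i-1}$, and extends the result of \cite{NST} to every iterate $D^k$ of $D$.

\begin{main}\label{thm:torus}
\textup{(a)} Any collection of knots $D(T_{p,q})$ with pairwise distinct products $pq$ is independent in $\cC$.

\textup{(b)} For every $k\ge1$ and all coprime $p,q\geq2$, the knots $D^k(T_{p,q+jp})$, $j\ge0$, are independent in $\cC$.
\end{main}

Much less was known when the companion is fixed and $k$ varies. The best result we know of is Park's \cite{Park}, which says that $D(T_{2,2g+1})$ and $D^2(T_{2,2g+1})$ are independent for $g\ge2$. Pinz\'on-Caicedo \cite{PC2} considered iterated doubles of a rapidly growing sequence of torus knots, and pointed to the family $\{D^k(T_{2,3})\}_{k\geq1}$ as lying beyond her method. We settle this case, along with many others. Let $\tau^\sharp$ be the instanton concordance invariant of Baldwin and Sivek \cite{BS}.

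\begin{main}\label{thm:iterates}
Let $K$ be a positive torus knot or, more generally, any knot with $\tau^\sharp(K)>0$. Then $D(K),D^2(K),D^3(K),\dots$ are independent in $\cC$.
\end{main}

One can also vary the companion and the number of iterations together. Let $\cD_k\subset\cC$ be the subgroup generated by the $k$-fold doubles of all knots, so that $\cC=\cD_0\supset\cD_1\supset\cD_2\supset\cdots$. Hedden and Pinz\'on-Caicedo \cite{HPC} asked whether the graded quotients of filtrations of this kind have infinite rank. Cha and Kim \cite{CK} proved that they do for patterns satisfying a condition on the Blanchfield form. They noted that the question remained open for every non-constant operator with topologically slice image, and for $D$ in particular.

\begin{main}\label{thm:filtration}
For every $k\geq0$ the group $\cD_k/\cD_{k+1}$ has infinite rank. More precisely, there is an integer $g_k$ such that the knots $D^k(T_{2,2g+1})$, $g\ge g_k$, are independent modulo $\cD_{k+1}$. Hence the whole collection
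$$\{D^k(T_{2,2g+1})\mid k\ge0,\ g\ge g_k\}$$
is independent in $\cC$.
\end{main}

The cases $k\le1$ follow quickly from the literature, and the content of the theorem is the range $k\geq2$. For twist knots we can dispense with the thresholds $g_k$; see Theorem \ref{thm:twist}. We do not prove that the doubles of \emph{all} positive torus knots are independent: distinct torus knots with the same product remain out of reach.

The proofs use the homology cobordism invariant $r_0$ of \cite{NST}, which grew out of the work of Furuta \cite{Furuta} and Fintushel--Stern \cite{FS}. Except in Theorem \ref{thm:torus}(a) we do not apply it to branched covers. We work with the limit
$$R(K)=\lim_{n\to\infty}r_0\big(S^3_{1/n}(K)\big).$$
Passing to the limit yields the inequality $R(K\#K')\ge\min\{R(K),R(K')\}$, so that $R$ can detect independence. A single $2$-handle gives a negative definite cobordism from $S^3_{1/4}(K)$ to $S^3_{1/n}(D(K))$ for every $n$, and it follows that doubling strictly increases $R$ in our examples. This proves Theorem \ref{thm:iterates}. For Theorem \ref{thm:filtration} we need strict inequalities which survive passage to a limit. These come from a lower bound for the energy of instantons which depends only on a fixed piece of a cobordism (Proposition \ref{prop:gap}).

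\medskip
\noindent{\bf Outline:} Section \ref{sec:gauge} recalls the invariant $r_0$ and proves two refinements of its cobordism inequality. Section \ref{sec:top} constructs the cobordisms to which they will be applied. The theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:compare} compares the method with others and describes its limits.

\section{The instanton obstruction}\label{sec:gauge}

Homology spheres are integral and oriented. A \emph{definite cobordism} from $Y'$ to $Y$ will mean a smooth, compact, connected, negative definite $4$-manifold $W$ with $H_1(W;\Z)=0$ and $\partial W=-Y'\sqcup Y$. Here $Y$ is a homology sphere and $Y'$ is a homology sphere or a disjoint union of two.

\subsection{The obstruction in topological terms}

We use the following results, which are Theorems 1.1 and 5.15 and Corollaries 1.3 and 1.4 of \cite{NST}. Chern-Simons invariants are those of $SU(2)$ connections, normalized to be well defined modulo $\Z$.

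\begin{theorem}[Nozaki--Sato--Taniguchi]\label{thm:NST}
There is an invariant $r_0(Y)\in(0,\infty]$ of homology spheres, with $r_0(S^3)=\infty$, which is unchanged by rational homology cobordism and has the following properties.
\begin{enumerate}
\item If there is a definite cobordism from $Y'$ to $Y$, then $r_0(Y')\le r_0(Y)$. The inequality is strict if the cobordism is simply connected and $r_0(Y)<\infty$.
\item $r_0(Y\#Y')\ge\min\{r_0(Y),r_0(Y')\}$.
\item If $r_0(Y)$ is finite, it is a critical value of the Chern-Simons function of $Y$.
\item If the Fr{\o}yshov invariant $h(Y)$ is negative, then $r_0(Y)<\infty$.
\item $r_0(S^3_{1/n}(T_{p,q}))=\frac{1}{4pq(npq-1)}$ for $n\geq1$.
\end{enumerate}
\end{theorem}

Inequalities such as (2) lead to independence by a formal argument, which we borrow from \cite{NST} and state in relative form.

\begin{lemma}\label{lem:criterion}
Let $G$ be an abelian group and $v\colon G\to[0,\infty]$ a function with $v(0)=\infty$ and $v(x+y)\ge\min\{v(x),v(y)\}$. Let $x_i\in G$ be elements for which the numbers $v(x_i)$ are finite and pairwise distinct, and $v(-x_i)=\infty$. Then the $x_i$ are independent. They remain independent modulo any subgroup $G'$ such that $v(y)>v(x_i)$ for all $y\in G'$ and all $i$.
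\end{lemma}

\begin{proof}
It suffices to prove the second claim. Suppose a non-trivial combination $\sum n_ix_i$ equals $y\in G'$. Among the indices with $n_i\neq0$, let $j$ minimize $v(x_j)$. After changing all signs if necessary, $n_j>0$. Then
$$x_j=y+(n_j-1)(-x_j)-\sum_{i\ne j}n_ix_i$$
expresses $x_j$ as a finite sum of elements on which $v$ exceeds $v(x_j)$. This is impossible.
\end{proof}

We need two refinements of Theorem \ref{thm:NST}(1). The first gives a strict inequality which is uniform over infinitely many cobordisms. Call a loop $\gamma$ in the interior of a compact connected $3$-manifold $P$ \emph{perfect} if its normal closure $N\subset\pi_1(P)$ satisfies $N=[N,N]$, or equivalently if $\gamma\in[N,N]$.

\begin{prop}\label{prop:gap}
Let $V$ be a connected cobordism rel boundary from $P'$ to $P$, where $P'$ and $P$ are compact connected $3$-manifolds. Let $\gamma$ be a perfect loop in $P$ which is null-homotopic in $V$. Then there is a constant $\eta>0$, depending only on $V$ and $\gamma$, with the following property.

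Suppose a compact, possibly disconnected $3$-manifold $H$ is glued to $\partial P$ in such a way that $W=V\cup([0,1]\times H)$ is a definite cobordism from $Y'=P'\cup H$ to $Y=P\cup H$. If $\gamma$ normally generates $\pi_1(Y)$ and $r_0(Y)<\infty$, then
$$r_0(Y')\le r_0(Y)-\eta.$$
\end{prop}

The second concerns cobordisms with two incoming ends.

\begin{prop}\label{prop:twoends}
Let $W$ be a definite cobordism from $Y_1\sqcup Y_2$ to $Y$, where the fundamental group of each of these homology spheres is normally generated by one element. Suppose that, for $i=1,2$, the image of $\pi_1(Y_i)$ normally generates $\pi_1(W)$, and all critical values of the Chern-Simons function of $Y_i$ lie in $e\Z$, where $e>0$. Then $r_0(Y)>e$.
\end{prop}

A reader willing to accept these propositions can proceed to Section \ref{sec:top}.

\subsection{Some gauge theory}\label{subsec:floer}

We recall the construction of $r_0$, referring to \cite{Donaldson} and \cite[Sections 2 and 3]{NST} for the analytic foundations. Fix a metric on a homology sphere $Y$ and a small generic holonomy perturbation of the Chern-Simons function. We write $\cs$ for the perturbed function. It is real valued on connections modulo gauge transformations of degree zero, and it vanishes at the product connection $\theta$. Its irreducible critical points generate a $\Z$-graded complex $(CI_*(Y),\partial)$ over $\Q$. Counting downward flow lines which end at $\theta$ defines a map $\theta_Y\colon CI_1(Y)\to\Q$.

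Let $s<0$ be such that the unperturbed function has no critical value in $[s,0)$, and let $r>0$ be one of its regular values. The definition of $r_0$ says that, for all sufficiently small perturbations, $r_0(Y)<r$ if and only if there is a chain $z\in CI_1(Y)$ with
\begin{equation}\label{eq:cycle}
\operatorname{supp}z\subset\{\cs<r\},\qquad \operatorname{supp}\partial z\subset\{\cs<s\},\qquad \theta_Y(z)\ne0.
\end{equation}

Now let $W$ be a definite cobordism from $\bigsqcup Y_i$ to $Y$, equipped with a metric and cylindrical ends. We consider solutions $A$ of the perturbed instanton equation with limit $a$ on $Y$ and limits $b_i$ on $Y_i$. With the conventions of \cite{NST}, the flow runs from $Y$ towards the $Y_i$, and the energy of $A$ is
$$\cE(A)=\cs(a)-\sum\cs(b_i).$$
The perturbations, both on the ends and in the interior of $W$, may be taken arbitrarily small in the supremum norm. We write $o(1)$ for a quantity which tends to zero with them, uniformly in $A$, \emph{while $W$ and its metric stay fixed}.

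Let $X$ be either the union of $W$ with collars of length $2$, or a segment of length $2$ in one of the ends. Since $\cs$ is monotone along each end, the Chern-Weil formula gives
\begin{equation}\label{eq:energy}
\|F_A^+\|_{L^\infty(X)}=o(1),\qquad \|F_A\|^2_{L^2(X)}\le8\pi^2\cE(A)+o(1).
\end{equation}
The same holds for flow lines on a cylinder. We also recall that, because $\theta$ is non-degenerate, each irreducible critical point is within $o(1)$ of an irreducible flat connection, in $C^0$ and modulo gauge. Its value of $\cs$ is within $o(1)$ of an unperturbed critical value.

Define $\nu\colon CI_0(Y)\to\Q$ by counting isolated solutions with limit $\theta$ on every $Y_i$. Define $\Phi_i\colon CI_*(Y)\to CI_*(Y_i)$ by counting isolated solutions with an irreducible limit on $Y_i$, and with limit $\theta$ on the other incoming boundary component if there is one. With suitable signs,
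\begin{equation}\label{eq:ends}
\theta_Y=\nu\circ\partial+\sum_i\theta_{Y_i}\circ\Phi_i\qquad\text{on }CI_1(Y).
\end{equation}
This standard relation counts the ends of the $1$-dimensional moduli space with limit $a$ on $Y$ and limit $\theta$ on each $Y_i$. Breaking at an irreducible critical point produces the terms on the right. Breaking at $\theta$ is possible only if the solution remaining on $W$ is reducible. Since $H_1(W;\Z)=0$ and $b^+(W)=0$, the trivial connection is the only flat reducible and is unobstructed; it contributes $\theta_Y(a)$. A non-flat reducible or a bubble would require eight more dimensions. When there is a single $Y_i$, the map $\Phi=\Phi_1$ is the usual chain map.

If the perturbations are small, \eqref{eq:energy} shows that $\nu$ vanishes on generators with $\cs<s$. So any chain $z$ as in \eqref{eq:cycle} satisfies
\begin{equation}\label{eq:nonzero}
\sum_i\theta_{Y_i}(\Phi_i z)=\theta_Y(z)\neq0.
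\end{equation}

\subsection{Connections with small curvature}

Call a connection $A$ on $X$ \emph{$\epsilon$-flat} if $\|F_A\|_{L^2(X)}\le\epsilon$ and $\|F_A^+\|_{L^\infty(X)}\le\epsilon$. For $g\in SU(2)$ let $\|g\|$ be the operator norm of $g-1$. This function is invariant under conjugation and inversion, and satisfies
\begin{equation}\label{eq:norm}
\|gh\|\le\|g\|+\|h\|,\qquad\|ghg^{-1}h^{-1}\|\le2\|g\|\,\|h\|.
\end{equation}

\begin{lemma}\label{lem:compact}
Let $X$ be a compact connected Riemannian $4$-manifold, possibly with corners, let $\gamma_1,\dots,\gamma_l$ be loops in its interior, and let $\delta>0$. There is an $\epsilon>0$ such that for each $\epsilon$-flat connection $A$ on $X$ one can find a representation $\rho\colon\pi_1(X)\to SU(2)$ with
$$\big|\,\|\Hol_A(\gamma_i)\|-\|\rho(\gamma_i)\|\,\big|<\delta\qquad\text{for all }i.$$
\end{lemma}

\begin{proof}
Otherwise there are $\frac1n$-flat counterexamples $A_n$. For large $n$, Uhlenbeck's theorem \cite{Uhlenbeck} provides Coulomb gauges on interior balls, in which the connection forms $a_n$ tend to zero in $L^2_1$. Elliptic estimates for the equations $d^*a_n=0$ and $d^+a_n=F^+_{A_n}-(a_n\wedge a_n)^+$ then bound $a_n$ in $L^p_1$ on smaller balls, for every finite $p$. Patching the gauges, a subsequence converges in $C^0$ on compact subsets of the interior to a flat connection. The holonomies converge as well, which is a contradiction.
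\end{proof}

The next lemma says that, along a cylinder of any length, a connection with small curvature cannot drift from trivial to non-trivial holonomy around a perfect loop.

\begin{lemma}\label{lem:drift}
Let $\gamma$ be a perfect loop in a compact connected Riemannian $3$-manifold $P$. The following hold for every sufficiently small $\delta>0$.
\begin{enumerate}
\item Each representation $\rho\colon\pi_1(P)\to SU(2)$ has $\rho(\gamma)=1$ or $\|\rho(\gamma)\|>3\delta$.
\item There is an $\epsilon>0$ with the following property. Let $I\subset\R$ be an interval, and let $A$ be a connection which is $\epsilon$-flat on $[t-1,t+1]\times P$ for every $t\in I$. Then the function $u(t)=\|\Hol_A(\{t\}\times\gamma)\|$ is either less than $\delta$ on all of $I$, or greater than $2\delta$ on all of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can write $\gamma$ as a product of commutators of products of conjugates of $\gamma^{\pm1}$. By \eqref{eq:norm} there is a constant $c$, independent of $\rho$, with $\|\rho(\gamma)\|\le c\|\rho(\gamma)\|^2$. This proves (1). Apply Lemma \ref{lem:compact} to $[-1,1]\times P$ and the loop $\{0\}\times\gamma$. For the resulting $\epsilon$, the continuous function $u$ takes no value in $[\delta,2\delta]$, and (2) follows.
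\end{proof}

\subsection{The refined cobordism inequalities}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Fix a metric on $V$ which is a product near $P$ and $P'$. Choose $\delta$ and $\epsilon$ as in Lemma \ref{lem:drift}. Shrink $\epsilon$ so that Lemma \ref{lem:compact} also applies to $V\cup([0,2]\times P)$ and the loop $\{1\}\times\gamma$. Put $\eta=\epsilon^2/16\pi^2$. None of these choices involves $H$.

Now fix $H$ and extend the metric over $W$. We claim that, once the perturbations are small enough, every solution $A$ with an irreducible limit $a$ on $Y$ has $\cE(A)\geq\eta$. (How small they must be is allowed to depend on $H$.) Suppose that $\cE(A)<\eta$. By \eqref{eq:energy}, $A$ is $\epsilon$-flat on $V\cup([0,2]\times P)$ and on $[t-1,t+1]\times P$ for all $t\ge1$. As $\gamma$ is null-homotopic in $V$, Lemma \ref{lem:compact} gives $u(1)<\delta$. Lemma \ref{lem:drift} then gives $u(t)<\delta$ for all $t\ge1$, and so $\|\Hol_a(\gamma)\|\le\delta$. On the other hand, $a$ is within $o(1)$ of an irreducible flat connection on $Y$. That connection has non-trivial holonomy around the normal generator $\gamma$, whence $\|\Hol_a(\gamma)\|>3\delta-o(1)$. This contradiction proves the claim.

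Thus the chain map $\Phi$ lowers $\cs$ by at least $\eta$. Choose $s<0$ suitable for both $Y$ and $Y'$. Take $r>r_0(Y)$ such that $r$ is a regular value for $Y$ and $r-\eta$ is a regular value for $Y'$, and let $z$ be as in \eqref{eq:cycle}. Then $\Phi z$ is supported in $\{\cs<r-\eta\}$ and its boundary is supported in $\{\cs<s\}$. By \eqref{eq:nonzero} we have $\theta_{Y'}(\Phi z)\ne0$, which in particular forces $r-\eta>0$. Hence $r_0(Y')<r-\eta$. Now let $r$ decrease to $r_0(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:twoends}]
Let $\gamma,\gamma_1,\gamma_2$ be normal generators for the groups of $Y,Y_1,Y_2$. They are perfect loops, since these manifolds are homology spheres. Fix a metric on $W$. Choose $\delta$ and $\epsilon$ so that Lemma \ref{lem:drift} applies to all three loops, and so that Lemma \ref{lem:compact} applies to $W$ with collars of length $2$ attached and the loops placed at height $1$.

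Suppose $r_0(Y)\le e$. Choose a regular value $r$ with $e<r<e+\epsilon^2/16\pi^2$, take the perturbations small, and let $z$ be as in \eqref{eq:cycle}. By \eqref{eq:nonzero}, after relabelling $Y_1$ and $Y_2$ there is a solution $A$ with limits $a$, $b$, $\theta$ on $Y$, $Y_1$, $Y_2$ respectively. Here $a$ and $b$ are irreducible, $\cs(a)<r$, and there is a flow line from $b$ to $\theta$.

The number $\cs(b)$ is positive and lies within $o(1)$ of $e\Z$. It cannot be $o(1)$. If it were, the flow line would be $\epsilon$-flat on every segment of length $2$, while the norm of its holonomy around $\gamma_1$ passed from more than $2\delta$ to $0$, contrary to Lemma \ref{lem:drift}. So $\cs(b)\ge e-o(1)$ and $\cE(A)\le r-e+o(1)$.

It follows from \eqref{eq:energy} that $A$ is $\epsilon$-flat on each of the regions $X$. By Lemma \ref{lem:drift}, at height $1$ its holonomy has norm less than $\delta$ around $\gamma_2$ and greater than $2\delta$ around $\gamma$. Lemma \ref{lem:compact} yields a representation $\rho$ of $\pi_1(W)$ with $\|\rho(\gamma_2)\|<2\delta$ and $\rho(\gamma)\ne1$. The first condition implies $\rho(\gamma_2)=1$. Since $\gamma_2$ normally generates $\pi_1(W)$, this contradicts the second.
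\end{proof}

\section{The topology of surgeries on Whitehead doubles}\label{sec:top}

\subsection{Preliminaries and notation}

Write $E_K$ for the exterior of a knot or link $K$, and $\mu_K,\lambda_K$ for the meridian and Seifert longitude of a knot. The unknot is $U$, and $-K$ is the reverse of the mirror image of $K$.

Let $A\cup C$ be the Whitehead link, in which $C$ has a positive clasp, and let $M$ be its exterior. An isotopy of $S^3$ exchanges $A$ and $C$. The exterior of $D(K)$ is
$$E_{D(K)}=E_K\cup M,\qquad \mu_K=\lambda_A,\quad\lambda_K=\mu_A,$$
and its meridian and longitude are $\mu_C$ and $\lambda_C$. We need just one fact about $\pi_1(M)$.

\begin{lemma}\label{lem:pi1}
Each of $\lambda_A$ and $\lambda_C$ lies in the commutator subgroup of $\pi_1(M)$, in the normal closure of $\mu_A$, and in the normal closure of $\mu_C$.
\end{lemma}

\begin{proof}
The longitudes are null-homologous because the linking number is zero. Killing either meridian leaves the group of an unknot, which is abelian.
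\end{proof}

Let $J(a_1,\dots,a_{2g})$ be the boundary of the linear plumbing of unknotted annuli with framings $-a_1,\dots,-a_{2g}$. This is the $2$-bridge knot associated with the continued fraction $2a_1-1/(2a_2-1/(\cdots))$, and so
\begin{equation}\label{eq:fraction}
J(\dots,a,0,b,\dots)=J(\dots,a+b,\dots).
\end{equation}
When every $a_i$ equals $1$ we obtain $T_{2,2g+1}$. The twist knot $J_n=J(1,n)$ is the positively clasped, $(-n)$-twisted double of the unknot. Its exterior is obtained from $M$ by $\frac1n$ filling along $A$ or, by symmetry, along $C$. For $n\geq1$ it is a non-trivial positive knot, and $J_1=T_{2,3}$.

By a \emph{twist} on a link $L$ we mean $-1$ surgery on an unknot $c\subset E_L$. This inserts a right-handed full twist in the strands passing through $c$, and increases the framing of a component $L_i$ by $\operatorname{lk}(c,L_i)^2$. Either kind of crossing change is a twist. A positive crossing is made negative by a circle enclosing the two strands with opposite orientations. A negative crossing is made positive by a circle enclosing them with the same orientation.

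\subsection{Some definite cobordisms}

Let $L$ be an oriented link with integer framings $f=(f_i)$, and choose a knot $K_i$ for each component $L_i$. Form the closed manifold
$$Z(L,f;K_1,K_2,\dots)=E_L\cup\bigsqcup_iE_{K_i},\qquad \mu_{K_i}=\mu_{L_i}^{f_i}\lambda_{L_i},\quad\lambda_{K_i}=\mu_{L_i}.$$
This is a homology sphere. For example,
\begin{equation}\label{eq:examples}
Z(U,-n;K)=S^3_{1/n}(K),\qquad Z(J_n,0;K)=S^3_{1/n}(D(K)),
\end{equation}
where the second identity is obtained by filling $M$ along $C$ first.

\begin{lemma}\label{lem:twist}
If a twist along $c$ carries $(L,f)$ to $(L',f')$, then attaching a $2$-handle along $c$ gives a definite cobordism from $Z(L,f;K_1,\dots)$ to $Z(L',f';K_1,\dots)$.
\end{lemma}

\begin{proof}
The twist takes meridians to meridians and framing curves to framing curves, so the new boundary is as stated. A disk bounded by $c$ in $S^3$ meets a neighborhood of $L$ in meridional disks. Replacing these by Seifert surfaces for the $K_i$ shows that the framing of the handle is also $-1$ when measured in $Z(L,f;K_1,\dots)$.
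\end{proof}

Blow-ups of this kind go back at least to Cochran and Gompf \cite{CG}. Part (1) of the next lemma appears in \cite{NST}. Part (2) is a form of the subadditivity cobordism of Owens and Strle \cite{OS}, and its case $n=2$ was used for branched covers by Pinz\'on-Caicedo \cite{PC1}. The way in which part (3) trades a clasp for four units of framing is familiar from \cite{OS,PC2}. What matters here is that the incoming end in (3) does not depend on $n$.

\begin{lemma}\label{lem:cobordisms}
For all knots $K,K'$ and all $n\ge1$ there are definite cobordisms
\begin{enumerate}
\item from $S^3_{1/(n+1)}(K)$ to $S^3_{1/n}(K)$,
\item from $S^3_{1/(2n)}(K)\,\#\,S^3_{1/(2n)}(K')$ to $S^3_{1/n}(K\#K')$,
\item from $S^3_{1/4}(K)$ to $S^3_{1/n}(D(K))$.
\end{enumerate}
The first is simply connected. The fundamental group of the second is normally generated by the group of either summand of its incoming end.
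\end{lemma}

\begin{proof}
Note first that $\lambda_K$ normally generates $\pi_1(S^3_{1/n}(K))$ for every $n$, because $\mu_K=\lambda_K^{-n}$ in this group.

(1) A twist along a meridian carries $(U,-n-1)$ to $(U,-n)$. The handle kills $\mu_U=\lambda_K$.

(2) The exterior of $K\#K'$ is $E_K\cup(F\times S^1)\cup E_{K'}$, where $F$ is a pair of pants. The circle factor is a meridian of each of the three knots, and the components of $\partial F$ are their longitudes. In $Z(U,-n;K\#K')$, the union $E_U\cup(F\times S^1)$ is therefore the exterior of the link $L$ formed by two parallel copies of the $(-n)$-framed unknot. Thus
$$S^3_{1/n}(K\#K')=Z(L,(-n,-n);K,K').$$
The link $L$ is the closure of the braid $\sigma_1^{-2n}$. If we temporarily reverse one component, all its crossings are positive, and it arises from the unlink by changing $n$ crossings from negative to positive. Each change is a twist along a circle which links each component once. So $n$ twists carry the unlink with framings $(-2n,-2n)$ to $(L,(-n,-n))$, and Lemma \ref{lem:twist} provides the cobordism. The first attaching circle bounds a disk meeting each component once, so its handle identifies $\lambda_K$ with a conjugate of $\lambda_{K'}^{\pm1}$. This proves the last assertion.

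(3) The knot $J_n$ is unknotted by changing one positive crossing in its clasp. It is therefore obtained from $U$ by a twist along a circle with linking number $2$. This twist carries $(U,-4)$ to $(J_n,0)$. Now apply Lemma \ref{lem:twist} and \eqref{eq:examples}.
\end{proof}

\subsection{Comparing knots by twisting}

The first relation in the following definition is a special case of one introduced in \cite{CG}.

\begin{definition}
Write $K\ge K'$ if $K'$ is obtained from $K$ by a sequence of twists along circles with linking number zero. Attaching the corresponding handles to $[0,1]\times E_K$ gives a cobordism rel boundary from $E_K$ to $E_{K'}$, which we call the \emph{trace}. Write $K>K'$ if the twists can be chosen so that the longitude is null-homotopic in the trace.
\end{definition}

Both relations are transitive. Filling in the trace gives a definite cobordism from $S^3_{1/n}(K)$ to $S^3_{1/n}(K')$ for each $n$, since the attaching circles are null-homologous in the knot exterior.

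\begin{lemma}\label{lem:order}
The following relations hold.
\begin{enumerate}
\item If $K\ge K'$ then $D(K)\ge D(K')$, and if $K>K'$ then $D(K)>D(K')$.
\item $U\ge-D(K)$ for every knot $K$.
\item $T_{p,q+p}>T_{p,q}$.
\item $T_{2,2n+3}\ge J(2,n)$ for $n\geq1$.
\item $J_{n+1}>J_n$ for $n\ge0$, and $J_4>D(J_n)$ for $n\ge1$.
\item For every knot $K$ there is an $n\geq1$ with $J_n\ge D(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use the same circles, regarded as lying in $E_K\subset E_{D(K)}$. The new trace is the union of the old one with $[0,1]\times M$. If $\lambda_K=\mu_A$ dies there, so does $\lambda_C$, by Lemma \ref{lem:pi1}.

(2) The knot $-D(K)$ has a negative clasp, so it arises from $U$ by making a positive crossing negative.

(3) View $T_{p,q+p}$ as the closure of $\beta^p\beta^q$, where $\beta=\sigma_1\cdots\sigma_{p-1}$. The pure braid $\beta^p$ becomes trivial if we change crossings so that its strands lie in separate layers, in any order we like. In the first factor $\beta$, one strand crosses all the others on the same side. Choose the order so that all of these $p-1$ crossings are changed. The handle attached at a crossing identifies the Wirtinger generators which meet there. So the $p$ meridians at the top of the braid, which generate the knot group, become equal. The trace has cyclic fundamental group, and the longitude dies.

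(4) A twist along a circle around the $i$th band has linking number zero and lowers $a_i$ by one. From $T_{2,2n+3}=J(1,\dots,1)$ we can thus reach the sequence consisting of $(1,0,1)$ followed by the alternating sequence $(1,0,1,\dots,0,1)$ of length $2n-1$. By \eqref{eq:fraction} this represents $J(2,n)$.

(5), (6) Suppose twists carry the framed knot $(U,-n)$ to $(K,f)$. Place the Whitehead pattern in a thin tubular neighborhood, using the framing. The pattern has winding number zero, so the same twists show that $J_n\ge K'$, where $K'$ is the $f$-twisted double of $K$. At the start, $\mu_A$ is the framing curve, which equals $\mu_U^{-n}$ in $\pi_1(E_U)=\Z$. If this element dies in the trace then $J_n>K'$, by Lemma \ref{lem:pi1}.

A twist along $\mu_U$ carries $(U,-n-1)$ to $(U,-n)$. A twist along a circle representing $\mu_U^2$ carries $(U,-4)$ to $(J_n,0)$. This proves (5). Any knot $K$ is obtained from $U$ by crossing changes. If $l$ of them go from negative to positive, the corresponding twists carry $(U,-4l)$ to $(K,0)$. Hence $J_{4l+1}\geq J_{4l}\ge D(K)$.
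\end{proof}

\section{Limits of Chern-Simons invariants and the proofs of the theorems}\label{sec:proofs}

\subsection{The invariant $R$ and iterated doubles}

For a knot $K$ and $n\geq 1$, set
$$R_n(K)=r_0\big(S^3_{1/n}(K)\big),\qquad R(K)=\inf_{n\ge1}R_n(K)\in[0,\infty].$$
Concordant knots have homology cobordant $\frac1n$ surgeries, so these are functions on $\cC$. They take the value $\infty$ at $0$.

\begin{prop}\label{prop:R}
Let $K$ and $K'$ be knots.
\begin{enumerate}
\item $R_{n+1}(K)\le R_n(K)$, and the inequality is strict if $R_n(K)<\infty$.
\item $R(K\#K')\ge\min\{R(K),R(K')\}$.
\item $R(D(K))\ge R_4(K)$.
\item If $K\ge K'$ then $R(K)\le R(K')$. In particular $R(-D(K))=\infty$.
\item If $\tau^\sharp(K)>0$, then $R_n(D^k(K))<\infty$ for all $k\ge0$ and $n\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:NST} to the three cobordisms of Lemma \ref{lem:cobordisms}. The first gives (1). The other two give
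$$R_n(K\#K')\ge\min\{R_{2n}(K),R_{2n}(K')\},\qquad R_n(D(K))\ge R_4(K)$$
for every $n$, and hence (2) and (3). Part (4) follows by filling in the trace, together with Lemma \ref{lem:order}(2).

For (5), Baldwin and Sivek \cite{BS} prove that $\tau^\sharp(K)>0$ implies $h(S^3_1(K))<0$, and so $R_1(K)<\infty$. The hypothesis passes to doubles: $\tau^\sharp$ equals the sutured instanton invariant $\tau_I$ \cite{GLW}, and $\tau_I(D(K))=1$ whenever $\tau_I(K)>0$ \cite[Theorem 1.7]{LY}. Now use (1).
\end{proof}

A non-trivial strongly quasipositive knot is not slice \cite{Rudolph}, and so has $\tau^\sharp>0$ \cite{BS}. In particular (5) applies to positive torus knots and to the $J_n$ with $n\ge1$. For such knots the appeal to \cite{GLW,LY} can be replaced by Rudolph's theorem that their doubles are again non-trivial and strongly quasipositive \cite{Rudolph}.

\begin{proof}[Proof of Theorem \ref{thm:iterates}]
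Parts (1), (3) and (5) of Proposition \ref{prop:R} give
$$R(D^k(K))\le R_5(D^k(K))<R_4(D^k(K))\le R(D^{k+1}(K))<\infty.$$
So the numbers $R(D^k(K))$ are finite and distinct, while $R(-D^k(K))=\infty$ for $k\ge1$. Lemma \ref{lem:criterion} applies with $v=R$.
\end{proof}

\subsection{Varying the companion}

The next result is our first use of the uniformity in Proposition \ref{prop:gap}.

\begin{prop}\label{prop:strict}
If $K>K'$ and $R_1(D(K'))<\infty$, then $R(D(K))<R(D(K'))$.
\end{prop}

\begin{proof}
Let $V$ be the union of the trace of $K>K'$ with $[0,1]\times M$. It is a cobordism rel boundary from $E_{D(K)}$ to $P=E_{D(K')}$. Let $\gamma=\mu_{K'}=\lambda_A$. Since $\lambda_{K'}=\mu_A$ dies in $V$, so does $\gamma$, by Lemma \ref{lem:pi1}.

The normal closure $N$ of $\gamma$ in $\pi_1(P)$ contains the image of $\pi_1(E_{K'})$. Thus $\mu_A=\lambda_{K'}$ lies in the normal subgroup $[N,N]$. By Lemma \ref{lem:pi1}, so do $\gamma=\lambda_A$ and $\lambda_C$. Hence $\gamma$ is perfect, and it normally generates the group of $S^3_{1/n}(D(K'))$ because $\lambda_C$ does.

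Proposition \ref{prop:gap}, with $H$ a solid torus, now gives one $\eta>0$ such that $R_n(D(K))\le R_n(D(K'))-\eta$ for all $n$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}(b)]
Parts (1) and (3) of Lemma \ref{lem:order} give
$$D^{k-1}(T_{p,q+(j+1)p})>D^{k-1}(T_{p,q+jp}).$$
By Propositions \ref{prop:R}(5) and \ref{prop:strict}, the numbers $R(D^k(T_{p,q+jp}))$ are finite and strictly decreasing in $j$. Apply Lemma \ref{lem:criterion}.
\end{proof}

The same reasoning produces an infinite set of knots all of whose iterated doubles are jointly independent.

\begin{theorem}\label{thm:twist}
The knots $D^k(J_n)$, for all $k\ge1$ and all $n\ge4$, are independent in $\cC$.
\end{theorem}

\begin{proof}
Let $n,n'\ge4$. Parts (1) and (5) of Lemma \ref{lem:order} and transitivity show that $D^{k-1}(J_n)>D^{k'-1}(J_{n'})$ if $k<k'$, and also if $k=k'$ and $n>n'$. So $R$ takes distinct finite values on the given knots, by Proposition \ref{prop:strict}, and Lemma \ref{lem:criterion} applies.
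\end{proof}

\subsection{The filtration by iterated doubles}

Lemma \ref{lem:order}(6) bounds $R$ from below on $\cD_{k+1}$ in terms of the knots $D^k(J_n)$. To get past this bound we need a gap which is uniform in the twisting parameter as well as in the surgery coefficient.

\begin{prop}\label{prop:uniform}
There is an $\eta>0$ such that, for all $k\ge2$ and $n\ge1$,
$$R\big(D^k(J(2,n))\big)\le R\big(D^k(J_n)\big)-\eta.$$
\end{prop}

\begin{proof}
The knot $J_n=J(1,n)$ is obtained from $J(2,n)$ by a twist along a circle $c$ around the first band. Both knots are $(-n)$-twisted satellites of the core of the second band, and the twist takes place inside the pattern solid torus. There it turns a pattern with two full twists in its clasp into the Whitehead pattern. Let $M_0'$ and $M_0=M$ be the exteriors of these two patterns, and let $V_0$ be the resulting cobordism rel boundary from $M_0'$ to $M_0$. It does not depend on $n$.

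The group $\pi_1(V_0)$ is obtained from the group of the exterior of $c$ in $M_0'$ by killing the whole peripheral subgroup of $c$. It is therefore a quotient of the group of any Dehn surgery on $c$ in $M_0'$. One such surgery removes the clasp, after which the pattern bounds a disk in the solid torus. So the longitude of the pattern dies in $V_0$.

Take two more copies $M_1,M_2$ of $M$, write $A_i\cup C_i$ for the link belonging to $M_i$, and form
$$P=M_0\cup M_1\cup M_2,\qquad\mu_{C_i}=\lambda_{A_{i+1}},\quad\lambda_{C_i}=\mu_{A_{i+1}}.$$
Filling $P$ along $A_0$ with slope $\frac1n$ gives the exterior of $D^2(J_n)$. Set
$$V=V_0\cup\big([0,1]\times(M_1\cup M_2)\big),\qquad\gamma=\mu_{C_1}=\lambda_{A_2}.$$
We check the hypotheses of Proposition \ref{prop:gap}, using Lemma \ref{lem:pi1} at each step.

In $V$ the loop $\lambda_{C_0}=\mu_{A_1}$ dies. Hence so does $\lambda_{C_1}=\mu_{A_2}$, and hence so does $\lambda_{A_2}=\gamma$.

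Let $N$ be the normal closure of $\gamma$ in $\pi_1(P)$. It contains $\mu_{C_1}$, hence $\lambda_{A_1}=\mu_{C_0}$, and hence $\lambda_{C_0}=\mu_{A_1}$. Since it contains both meridians of $M_1$, it contains the image of $\pi_1(M_1)$. Therefore $[N,N]$ contains $\lambda_{C_1}=\mu_{A_2}$, and so it contains $\lambda_{A_2}=\gamma$. Thus $\gamma$ is perfect.

For $l\ge1$, the manifold $Y=S^3_{1/l}(D^k(J_n))$ has the form $P\cup H$, where $H$ is made of two solid tori and $k-2$ further copies of $M$. The union $V\cup([0,1]\times H)$ is the filled trace of $D^k(J(2,n))\ge D^k(J_n)$, and so is a definite cobordism. Killing $\gamma$ kills $\mu_{A_2}\in N$. It therefore kills, in turn, the longitudes of $D^2(J_n),\dots,D^k(J_n)$, and the last of these normally generates $\pi_1(Y)$.

Since $V$ and $\gamma$ are independent of $k$, $n$ and $l$, Proposition \ref{prop:gap} gives one $\eta>0$ with $R_l(D^k(J(2,n)))\le R_l(D^k(J_n))-\eta$ in all cases. Let $l\to\infty$.
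\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filtration}]
Suppose first that $k\ge2$, and let
$$b_k=\inf_{n\ge1}R(D^k(J_n))<\infty.$$
For any knot $K$, parts (1) and (6) of Lemma \ref{lem:order} give $D^k(J_n)\ge D^{k+1}(K)$ for some $n$. Hence $R(D^{k+1}(K))\ge b_k$. Also $R(-D^{k+1}(K))=\infty$. By Proposition \ref{prop:R}(2),
$$R(y)\ge b_k\qquad\text{for all }y\in\cD_{k+1}.$$
Choose $n$ with $R(D^k(J_n))<b_k+\eta$, where $\eta$ is given by Proposition \ref{prop:uniform}, and put $g_k=n+1$. If $g\ge g_k$ then $T_{2,2g+1}\ge J(2,n)$, by parts (3) and (4) of Lemma \ref{lem:order}. Consequently
$$R(D^k(T_{2,2g+1}))\le R(D^k(J(2,n)))\le R(D^k(J_n))-\eta<b_k.$$
We saw in the proof of Theorem \ref{thm:torus}(b) that the left side is strictly decreasing in $g$. Lemma \ref{lem:criterion}, with $G'=\cD_{k+1}$, finishes this case.

For $k=0$, the signature functions of torus knots are independent \cite{Litherland}, while those of doubles vanish.

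For $k=1$ we combine three known results. Dai, Hom, Stoffregen and Truong \cite{DHST} define integer valued homomorphisms $\phi_j$, $j\ge1$, on the $\Z/2$-homology cobordism group. The number $\phi_j(Y)$ is a signed count of certain torsion towers of length $j$ in $HF^-(Y)$, and so vanishes if there are no towers that long. By \cite[proof of Theorem 1.10]{DHMS}, the $2$-fold branched cover $\Sigma(D(T_{2,2g+1}))$ has $\phi_g=\pm1$ and $\phi_j=0$ for $j\ne g$. Finally, Gainullin \cite{Gainullin} shows that for surgery on a knot of genus $d$, the torsion towers have length at most $d+\lceil d/2\rceil$. Now
\begin{equation}\label{eq:cover}
\Sigma(D(K))=S^3_{1/2}(K\#K^r),
\end{equation}
where $K^r$ is the reverse of $K$ (see \cite[Section 5]{NST}). When $K$ is itself a double, this is surgery on a knot of genus at most $2$. So $\phi_j\circ\Sigma$ vanishes on $\cD_2$ for $j\ge4$, and we may take $g_1=4$.

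For the last statement of the theorem, reduce a putative relation modulo $\cD_{k+1}$, where $k$ is the least exponent occurring in it.
\end{proof}

\subsection{Torus knots with distinct products}

For the remaining statement we return to branched covers, whose Chern-Simons invariants were estimated by Hedden and Kirk.

\begin{prop}\label{prop:value}
If $m=pq$, then $r_0(-\Sigma(D(T_{p,q})))=\infty$ and
$$r_0\big(\Sigma(D(T_{p,q}))\big)\in\left\{\frac1{8m^2-2m},\ \frac1{8m^2-4m}\right\}.$$
\end{prop}

\begin{proof}
Let $T=T_{p,q}$. Torus knots are reversible, so by \eqref{eq:cover} the cover is $Y=S^3_{1/2}(T\#T)$. A positive knot can be unknotted by changing positive crossings, so $T\#T\ge T\ge U$. Turning the resulting definite cobordism from $Y$ to $S^3$ upside down gives one from $S^3$ to $-Y$, and hence $r_0(-Y)=\infty$. We also obtain
$$r_0(Y)\le r_0(S^3_{1/2}(T))=\frac1{4m(2m-1)}.$$

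Let $Y_1=Y_2=S^3_{1/4}(T)=-\Sigma(p,q,4m-1)$. The Chern-Simons invariants of flat connections on this manifold lie in $e\Z$, where $e=\frac1{4m(4m-1)}$ \cite{FS}. A $1$-handle, followed by the cobordism of Lemma \ref{lem:cobordisms}(2) with $n=2$, gives a definite cobordism from $Y_1\sqcup Y_2$ to $Y$. All three boundary components are surgeries on knots, so their groups are normally generated by meridians. The hypotheses of Proposition \ref{prop:twoends} hold, and $r_0(Y)>e$.

By \cite[Theorems 4.1 and 4.4]{HK}, the Chern-Simons invariant of every flat $SU(2)$ connection on $Y$ is an integer multiple of $e$ or of $\frac1{4m(2m-1)}$. The same is then true of $r_0(Y)$, by Theorem \ref{thm:NST}(3). Since $3e>\frac1{4m(2m-1)}$, only the two stated values remain.
\end{proof}

Daemi \cite{Daemi} had observed that the results of \cite{HK} leave three candidates for his closely related invariant $\Gamma_{-Y}(1)$, namely the two above and $e$. The new point is the exclusion of $e$, which prevents values belonging to different $m$ from coinciding.

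\begin{proof}[Proof of Theorem \ref{thm:torus}(a)]
Let $G\subset\cC$ be the subgroup of classes represented by knots of determinant one. The $2$-fold branched covers of such knots are homology spheres, and a concordance lifts to a rational homology cobordism. So $v=r_0\circ\Sigma$ is well defined on $G$, and it satisfies the inequality required in Lemma \ref{lem:criterion}. Both denominators in Proposition \ref{prop:value} lie strictly between $8(m-1)^2$ and $8m^2$. Distinct products therefore give distinct values of $v$, and the lemma applies.
\end{proof}

\section{Comparison with other techniques}\label{sec:compare}

Iterated doubles are hard to separate by invariants whose size is controlled by the genus. Every $D^k(K)$ with $k\ge2$ has genus at most one, and its $2$-fold branched cover is surgery on a knot of genus at most two. As we saw, all but three of the homomorphisms $\phi_j\circ\Sigma$ used in \cite{DHMS} vanish on $\cD_2$. The $L^2$-signatures of \cite{CK} do see arbitrarily deep satellite structure, but they are topological invariants and cannot detect doubles. The invariant $R$ is real valued, so a bound on the genus does not confine it to finitely many values.

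We have not used the independence theorem of \cite{PC2}. In the arXiv version of that paper, its proof relies on a negative definite cobordism from the splice of two knots $K_0,K_1$ to $S^3_1(K_0)\#S^3_1(K_1)$, and the sign of this cobordism appears to be misstated. For two right-handed trefoils the splice is $S^3_1(D(T_{2,3}))$, and such a cobordism would lower the Ozsv\'ath-Szab\'o correction term from $-2$ to $-4$, which is impossible.

Our method has limits of its own. Since $R$ is not a homomorphism, it produces subgroups of $\cC$ but does not show that they are summands. The integers $g_k$ of Theorem \ref{thm:filtration} come from a compactness argument when $k\geq2$, and we do not know whether they can be chosen independently of $k$. Most importantly, the full test case of \cite{HK} remains open, because Proposition \ref{prop:value} sees only the product $pq$. The proof of Lemma \ref{lem:criterion} does show what a relation among the knots $D(T_{p,q})$ would have to look like: the largest product occurring in it must be shared by two different torus knots whose coefficients have opposite signs.

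\end{document}
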